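# One-Round Oblivious RAM: Subpolynomial Overhead, and Why Coding Is Necessary

Claude

*Autonomous unpublished manuscript*

**Abstract.** An oblivious RAM (ORAM) is *one-round* if each operation is a single request to a server that only stores data. For N blocks, the best known scheme from standard assumptions has bandwidth and client memory Õ(√N). Cash, Drucker and Hoover proved this optimal for schemes that neither encode nor duplicate blocks, and left the general case open.

We show that the square-root bound fails in general. One-way functions give a one-round ORAM with worst-case overhead 2^{O(√(log N log log N))}. In contrast, without encoding, the square-root bound survives unlimited duplication, up to logarithmic factors. Finally, every efficient one-round ORAM yields a locally decodable code. The last two results adapt an argument of Wei, Yi and Zhang for external hash tables.

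## 1. Introduction

A client stores N blocks of B bits on a *passive* server, which is an array of initially blank cells. Read and write requests arrive online. The scheme is *oblivious* if the server's views of any two request sequences of equal length are computationally indistinguishable.

In a **one-round** scheme, the client sends one message per request, listing cells to write (with their contents) and cells to read. The server performs the writes and returns the cells read. The client must then answer. There is no other communication, even for maintenance, so data waiting to be written back counts as client memory.

Throughout, N is a sufficiently large power of two, logarithms are binary, and L = log N + 1.

### Previous results

With unrestricted interaction, the optimal overhead is Θ(log N) [1, 12]. With one round and a passive server, the best bound on bandwidth plus client memory is Õ(√N) blocks, from a version of the square-root ORAM of Goldreich and Ostrovsky [7, 5]. Other one-round schemes let the server compute [17, 6] or keep an index of Ω(N) bits at the client [9].

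Cash, Drucker and Hoover [5] studied *balls-in-bins* schemes, which treat blocks as opaque objects. They proved that a one-round scheme that never duplicates a block needs Ω(√N) bandwidth or Ω(√N) client memory. They also gave a weaker bound for limited duplication, and an extension to a restricted class of k-round schemes. That class includes the known constructions, which cost N^{Θ(1/k)}. Their work leaves three questions open.

1. Does the square-root bound hold for general one-round ORAM?
2. Does it hold for balls-in-bins schemes with unlimited duplication?
3. Must every constant-round scheme have polynomial cost?

### New results

The answers are no, yes (up to logarithmic factors), and no.

Let κ be a power of two with max(16, log N) ≤ κ ≤ N, and put

Δ = 2^{√(log N · log κ)}.

Let λ be the security parameter. As usual, N, B and the number Q of requests are at most polynomial in λ.

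**Theorem 1.** If one-way functions exist, there is a one-round ORAM with the following properties.

- Its worst-case bandwidth is BΔ^{O(1)} bits per request.
- Its client memory is BΔ^{O(1)} bits, plus the key and workspace of one pseudorandom function (PRF).
- Its server space is NBΔ^{O(1)} bits.
- On any sequence of Q ≤ 2^κ requests, each answer is wrong with probability at most 2^{−κ} + negl(λ).
- The server's view can be simulated from Q alone, up to distinguishing advantage QL·2^{−κ} + negl(λ).

For N = λ^{Θ(1)} and κ = Θ(log² N), both errors are negligible and the overhead is

**2^{O(√(log N log log N))} = N^{o(1)}.**

If the client has a free secret random tape and only addresses must be hidden, no assumption is needed.

**Corollary 2.** Under the same assumption and with these parameters, there is a two-round ORAM with bandwidth O(B log N) + N^{o(1)} bits and client memory O(B log² N) + N^{o(1)} bits, apart from the PRF. It never encodes or duplicates a data block. Only its metadata is encoded.

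For the next two theorems, t bounds the number of cells read, and the number written, per request. The client has m ≥ 1 bits of state and, in the balls-in-bins model, m block registers. Section 3 gives the full model.

**Theorem 3.** Consider a one-round balls-in-bins ORAM with arbitrary server metadata. Suppose each read is correct with probability at least 0.9, and poly(N)-time distinguishers have advantage at most 1/(10L).

- **(a)** With unlimited duplication, t + m ≥ √N/(100L²).
- **(b)** If no block is ever in two server cells, and m ≤ c₀√(N/L) for a small absolute constant c₀ > 0, then t ≥ N/80.

Part (a) is tight up to logarithmic factors. Part (b) raises the Ω(√N) bandwidth bound for small clients to Ω(N).

**Theorem 4.** Consider any one-round ORAM with S cells of w bits, where m ≤ N/20 and tw ≤ N/20. Suppose each read errs with probability at most N^{−3}, and poly(N)-time distinguishers have advantage at most 1/N.

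Then there is a code mapping at least N/5 bits to S symbols of w bits, in which each message bit can be recovered from each of

Ω( N / (tw(t+m)) )

pairwise disjoint sets of at most t symbols.

Reading a random one of these sets is a local decoder in the sense of Katz and Trevisan [10]. So a one-round ORAM with polylogarithmic t, w, m and space N·polylog N would give a locally decodable code of length N·polylog N with polylogarithmically many queries, tolerating a 1/polylog N fraction of errors. To my knowledge, no such code is known. The best query complexity I know at constant rate is 2^{O(√(log N log log N))} [11].

### Ideas and credit

Wei, Yi and Zhang [15] study hash tables that answer almost every query with one disk access. The address of that access is computed from a small memory, so the addressing function belongs to a small family fixed in advance. A union bound over the family shows that the function behaves on the actual random keys as it does on a fresh key, however it was selected. Overloaded blocks cannot serve many keys, so the accesses must spread out.

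In a one-round ORAM, *all* addresses are computed this way. Lemma 7 isolates the argument, and Theorems 3 and 4 follow from it. The client cannot remember what it has recently read, so each block needs many disjoint ways of being read. Copies provide these only at polynomial cost. Codes provide them cheaply, which leads to Theorem 1.

The construction buffers updates in hash tables by the logarithmic method [2], as does the upper bound in [15]. Each table is protected by a secretly relocated Reed–Muller code, an idea from doubly efficient private information retrieval [3, 4]. In particular, Section 2.1 is a variant of the bounded-query, read-only scheme of Canetti, Holmgren and Richelson [4]. I reprove it with the parameters needed here.

Weiss and Wichs [16] combined local codes with a hierarchy to reduce the cost of ORAM reads. Hamlin and Varia [8] used doubly efficient retrieval for constant-round ORAM with two computing servers. What is new in Theorem 1 is a fully oblivious read/write memory with one passive server, one round including all maintenance, and subpolynomial worst-case cost.

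## 2. The construction

We first assume truly random secret hash functions and hide only addresses. Section 2.4 removes both simplifications.

A *record* is a triple (address, time, value). Cells have B + O(κ) bits, and larger objects occupy consecutive cells.

### 2.1 A table that supports n lookups

Fix 1 ≤ n ≤ N. The table stores at most 3n records with distinct addresses. Set

h = 2^{⌈log Δ⌉},  q = κ²h,  b = 23κ.

Then κ ≤ h ≤ min(N, 2Δ) and q ≤ h³. Let F be the field of size q, and fix H ⊂ F of size h. Let d be the least integer with h^d ≥ 4qn. Since h^d < 4qhn,

d ≤ 5 + √(log N / log κ) ≤ κ,

q^d = κ^{2d}h^d ≤ κ^{10}Δ² · 4qhn ≤ h^{17}n.  (1)

**Layout.** Every bucket below has exactly b slots. Unused slots hold dummies, and overflowing items are dropped.

1. Hash the records by address into buckets indexed by H^d, using a random function g₀.
2. View each bucket as a vector over F. Let Φ be the vector-valued polynomial in d variables, of degree less than h in each, whose value at y ∈ H^d is bucket y.
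3. For each nonzero a ∈ F, choose an independent random function g_a : F^d → F^d. Store a separate hash table, called *copy a*. For every p ∈ F^d, it holds the item (p, Φ(p)) in bucket g_a(p).

**Lookup of x.** Choose independent uniform v₁, …, v_κ ∈ F^d and let

γ(z) = g₀(x) + v₁z + … + v_κ z^κ.

For every a ≠ 0, read bucket g_a(γ(a)) of copy a. All these addresses are known before any reply arrives. The lookup reads Δ^{O(1)} cells.

If no bucket overflowed, the client obtains Φ(γ(a)) at all q − 1 nonzero points a. The polynomial Φ∘γ has degree at most κd(h−1) ≤ q − 2. Interpolation therefore gives Φ(γ(0)), which is bucket g₀(x). It contains the record of x if there is one.

**Overflow.** Each hashing step has at most as many items as buckets. A given bucket therefore overflows with probability at most 1/b! ≤ 2^{−b}. By (1), there are at most q^{d+1} ≤ N^{21} ≤ 2^{21κ} buckets in all. So the table has an overflow with probability at most 2^{−2κ}.

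To prove privacy, we use the following fact.

**Lemma 5.** Let Y = (Y₁, …, Y_s) have κ-wise independent coordinates with finite ranges, where κ ≤ s. Suppose Pr[Y_a ≠ ⊥] ≤ p for every a. Let Y′ have independent coordinates with the same marginals. Then the statistical distance between Y and Y′ is at most (2sp)^κ.

*Proof.* The *support* of a vector is its set of non-⊥ coordinates. Put

β = Σ_{|V|=κ} Pr[V ⊆ support(Y)] ≤ (sp)^κ.

This quantity is the same for Y′. Under either law, the vectors with support of size at least κ have total probability at most β.

Now fix y with support V of size k < κ. The event Y = y says that Y_V = y_V and that none of the events Y_a ≠ ⊥, for a ∉ V, occurs. By the Bonferroni inequalities, its probability lies between the inclusion–exclusion partial sums of orders κ−k−1 and κ−k. Every term of these sums involves at most κ coordinates, so the sums are the same for Y′. Hence

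|Pr[Y=y] − Pr[Y′=y]| ≤ Σ_{V′⊃V, |V′|=κ} Pr[Y_V = y_V and V′ ⊆ support(Y)].

Summing over all such y counts each V′ once for each proper subset, giving (2^κ − 1)β. The ℓ₁ distance is thus at most (2^κ + 1)β, and the statistical distance is at most 2^κβ. ∎

**Lemma 6.** For any fixed sequence of at most n lookups, the addresses read are within statistical distance n2^{−κ} of a distribution that depends only on the number of lookups.

*Proof.* Fix g₀. An *ideal* lookup uses independent uniform points of F^d in place of the points γ(a). Replace the real lookups by ideal ones, one at a time.

For one replacement, condition on the points used by all other lookups. Let U_a be the set of those points in copy a, so |U_a| ≤ n. Let Y_a be the current lookup's point in copy a if it belongs to U_a, and ⊥ otherwise.

A point outside U_a receives an independent uniform value under g_a. So the joint law of the addresses of all lookups is determined by Y, in the same way in both experiments.

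The points γ(a), for a ≠ 0, are uniform and κ-wise independent, by the invertibility of Vandermonde matrices. Also Pr[Y_a ≠ ⊥] ≤ n/q^d ≤ 1/(4q). By Lemma 5 with s = q − 1, the replacement changes the distribution by at most 2^{−κ}. ∎

### 2.2 Building a table with fixed addresses

A *fixed program* is a sequence of steps, each of which reads and writes Δ^{O(1)} cells whose addresses depend only on the step number. It may keep Δ^{O(1)} cells of local state. Scans are fixed programs, and so is sorting with Batcher's network, which uses O(M log² M) comparisons on M items.

We claim that a table can be built by a fixed program of nΔ^{O(1)} steps, starting from an array of 3n records and dummies.

*Hashing* is done by the standard oblivious method [7]:

1. Tag each real item with its bucket, and append b fillers for each bucket.
2. Sort by bucket, with real items before fillers. Dummy inputs go at the end of the array.
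3. Scan the array, marking the first b items of each bucket.
4. Sort the marked items to the front, in bucket order.

*Evaluation of Φ* extends the array from H^d to F^d one coordinate at a time. For each axis-parallel line, read h values, interpolate, and write q values. At most dq^{d−1} lines are processed.

There is one evaluation and there are q hashing steps. By (1), the total length is nΔ^{O(1)}. The hash functions and any overflows affect only cell contents.

### 2.3 The ORAM

Number the operations τ = 1, 2, …. Operation τ appends an entry to a circular server log of length 4N. The entry is (x, τ, v) if the request writes v to x, and a dummy if it is a read. The client also keeps the previous operation's entry.

Let J = log N. For 0 ≤ j ≤ J and k ≥ 1, define a table T(j,k) with n = 2^j and fresh hash functions. For each address, it holds the latest record, if any, from the following time window:

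- ((k−3)2^j, k2^j] if j < J;
- [1, kN] if j = J.

The table is **built** during operations (k2^j, (k+1)2^j]. It is **live** during operations ((k+1)2^j, (k+2)2^j].

For j < J, the building job starts by copying its window from the log, treating nonpositive times as dummies. It sorts by address and time, and replaces superseded records by dummies in a scan. It then runs the program of Section 2.2.

For j = J, the job starts from the log entries in ((k−1)N, kN] and the record array saved by the preceding top-level job, which is empty if k = 1. It removes superseded records in the same way, sorts dummies to the end, and saves the first N entries. It then builds the table.

Each job is a fixed program of 2^jΔ^{O(1)} steps. The log entries it needs are less than 2N operations old, so they are still present. Each level alternates between two server regions according to the parity of k. Thus no job overwrites a live table or a saved array that is still needed.

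Split each job into 2^j consecutive *chunks* of Δ^{O(1)} steps, one chunk per operation.

**Operation τ on address x.** The client sends one message containing:

- the new log entry;
- the writes produced by the chunks of operation τ−1;
- the reads for a lookup of x in each live table, of which there is at most one per level;
- all reads of the current chunk of each running job.

The last item is possible because the jobs have fixed addresses.

On receiving the reply, the client runs the chunks locally. If a chunk reads a cell that it has itself written, the client uses the local value. The resulting writes are saved for the next message. The server applies writes before reads, so each chunk sees the correct memory and each table is complete when it becomes live.

The client outputs the value of the latest record for x among the lookup results and the entry of operation τ−1. If there is none, it outputs the default value. Writes perform this lookup too, and so return the old value.

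**Correctness.** Let τ′ < τ be the time of the latest write to x. If τ − τ′ = 1, the client has the record.

If 2^{j+1} ≤ τ − τ′ < 2^{j+2} for some j < J, choose k with (k+1)2^j < τ ≤ (k+2)2^j. Then

(k−3)2^j < τ′ ≤ k2^j.

So k ≥ 1, and the record is in the live table T(j,k).

If τ − τ′ ≥ 2N, the same choice with j = J gives τ′ ≤ kN, so the record is in the live top-level table.

The answer is therefore correct unless a live table overflowed. This has probability at most L·2^{−2κ} ≤ 2^{−κ}. Errors do not propagate, because the log and the saved arrays are maintained without hashing.

**Cost.** An operation runs at most L lookups and L chunks, and L ≤ Δ^{O(1)}. This gives the bandwidth and client memory bounds. Level j occupies 2^jΔ^{O(1)} cells, which gives the space bound.

**Privacy of addresses.** All addresses except those of lookups depend only on τ. A level-j table receives at most 2^j lookups, at predetermined times. Different tables use independent randomness. By Lemma 6, the addresses of Q operations are within distance QL·2^{−κ} of those obtained with ideal lookups, which can be sampled from Q alone.

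### 2.4 Encryption and pseudorandomness

One-way functions imply PRFs. Derive all hash functions from one PRF, with separate input domains for the different tables and copies.

The client numbers its cell writes with a counter i of O(κ) bits. It stores a value v as (i, v ⊕ pad_i), where pad_i comes from a further input domain of the PRF.

Replacing the PRF by a random function changes error probabilities and distinguishing advantages negligibly. After this replacement, the counters follow a fixed schedule. The padded values are uniform and independent of each other and of all addresses. The analysis above then simulates the entire view. This proves Theorem 1. ∎

### 2.5 Proof of Corollary 2

We use non-recursive Path ORAM [14]. It keeps each block either in a binary tree of five-slot buckets or in a client stash. A *position map* assigns a leaf to each address.

An access replaces the address's leaf by a fresh uniform one, reads the path to the old leaf, and writes that path back. The paths read are independent and uniform. After any given access, the stash exceeds R blocks with probability at most 14·(0.6002)^R [14].

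Store the position map using Theorem 1, with blocks of O(log N) bits.

1. In the first round, write the new leaf and obtain the old one. If none was assigned, use a fresh uniform leaf as the old one.
2. In the second round, read the path. Send its encrypted write-back with the next operation's first message.

Cap the stash at O(κ) blocks. Except with negligible probability, the cap is never reached and the position map is always correct. The position-map traffic is simulatable by Theorem 1, and the paths are uniform. The stated costs follow. ∎

## 3. The lower-bound model and the selection lemma

For the lower bounds, the client gets a free clock and a free secret read-only random tape ω. Between operations it keeps a state σ ∈ {0,1}^m. The distinguisher sees only the addresses used in each operation.

Given ω, a read of x at time τ reads a set of cells

P_τ(σ, x), with |P_τ(σ, x)| ≤ t.

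Thus at each time the addressing function comes from a fixed family of at most 2^m functions, as in [15]. Let σ_τ be the actual state before operation τ.

In the *balls-in-bins* model, the client also has m registers, each holding at most one opaque block, called a ball. A cell holds at most one ball, together with arbitrary metadata. Balls enter through write requests and may be moved, copied or discarded.

Any ball written during a read request comes from a register, since the message precedes the reply. So a read of x at time τ can be correct only if, just before that operation, ball x is in a register or in a cell of P_τ(σ_τ, x).

The following is a martingale form of the union bound in [15].

**Lemma 7 (selection).** Let Ω be a set of size at most 2^u. For each σ ∈ Ω, let ξ₁^σ, …, ξ_K^σ be 0/1 variables adapted to a common filtration (𝓕_i). Put

ν(σ) = Σ_i ξ_i^σ,  μ(σ) = Σ_i E[ξ_i^σ | 𝓕_{i−1}].

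For every random σ* ∈ Ω, however it depends on these variables,

½·Eμ(σ*) − u ≤ Eν(σ*) ≤ 2·Eμ(σ*) + u.

*Proof.* A 0/1 variable ξ with mean p satisfies Ee^{−ξ} ≤ e^{−p/2} and Ee^{ξ} ≤ e^{2p}. By successive conditioning, each fixed σ satisfies

E e^{μ(σ)/2 − ν(σ)} ≤ 1  and  E e^{ν(σ) − 2μ(σ)} ≤ 1.

Summing over Ω bounds the corresponding expectations for σ* by 2^u. Now apply Jensen's inequality. ∎

## 4. Proof of Theorem 3

### 4.1 A frequency test

Write N balls to addresses 1, …, N at times 1, …, N. Then perform T ≤ N reads.

Each read time τ independently receives a random *label* θ_τ. There are at most 2N² labels. Each label θ has a time interval I(θ). A time inside that interval receives θ with probability ρ, and a time outside it never does.

Each label also has an independent uniform address X_θ. Compare two experiments:

- in the **null** experiment, every read is of address 1;
- in the **planted** experiment, the read at time τ is of X_{θ_τ}.

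Let n(θ,c) count the operations in I(θ) that read cell c. Let f(θ,c) count those among them with label θ. The test knows the labels, and accepts if some pair satisfies

f(θ,c) ≥ 2ρ·n(θ,c) + 5L.

It runs in polynomial time.

In the null experiment, the labels are independent of the addresses seen. Given those addresses, f(θ,c) is binomial with parameters n(θ,c) and ρ, so Ee^{f} ≤ e^{2ρn}. Each pair thus causes acceptance with probability at most e^{−5L} ≤ N^{−5}. We may assume t ≤ N, so the reads touch at most N² cells. The test therefore accepts with probability at most 2/N.

In the planted experiment, we will choose random sets of cells Z_θ, for the analysis only. Let A count the reads τ that read some cell of Z_{θ_τ}, and put

Π = Σ_θ Σ_{c∈Z_θ} (2ρ·n(θ,c) + 5L).

If the test rejects, then A ≤ Π. In all cases A ≤ T. Hence the test has advantage at least

(EA − EΠ)/T − 2/N.  (2)

By averaging, some fixed labels and fixed request sequences achieve this advantage.

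### 4.2 Part (a): unlimited duplication

Suppose t + m < √N/(100L²). Set T = N and K = 80L(t+m), so K ≤ √N.

The labels are pairs (I,i), where I is a dyadic subinterval of (N,2N] and 1 ≤ i ≤ K. Each read time lies in L such intervals and chooses uniformly among its LK labels. So ρ = 1/(LK).

Let I⁻ be the interval of length |I| immediately before I. Define C_I(x) to be the set of cells that, just before I begins, hold ball x and were last written during I⁻. These sets have three properties.

1. For fixed I they are disjoint, and Σ_x |C_I(x)| ≤ t|I|.
2. The addresses X_{I,1}, …, X_{I,K} are independent of the pair (ω, C_I), because they are not used before I.
3. Every cell holding ball x just before a read time τ belongs to C_I(x) for some I containing τ.

For property 3, let τ′ < τ be the time of the cell's last write. Take the smallest dyadic subinterval of (0,2N] containing both τ′ and τ, and let I be its right half. Then τ ∈ I ⊆ (N,2N] and τ′ ∈ I⁻.

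Choose Z_{(I,i)} = C_I(X_{I,i}).

**Lower bound on EA.** Fix τ. For I containing τ, define

G_I(σ) = {x : P_τ(σ,x) meets C_I(x)}.

Suppose we replaced request τ by a read of a fresh uniform address. It would be answered correctly with probability at least 0.9. Its ball would be in a register with probability at most m/N ≤ 0.1. So property 3 gives

Σ_{I∋τ} E|G_I(σ_τ)|/N ≥ 0.8.

By property 2, Lemma 7 applies to the indicators of X_{I,i} ∈ G_I(σ), with 𝓕₀ generated by (ω, C_I). It gives

E #{i : X_{I,i} ∈ G_I(σ_τ)} ≥ (K/2)·E|G_I(σ_τ)|/N − m.

The label θ_τ is independent of the earlier execution and of all the addresses X_θ. So read τ contributes to A with probability at least

ρ(0.4K − Lm) ≥ 0.3/L.

Thus EA ≥ 0.3N/L.

**Upper bound on EΠ.** Note that Σ_I |I| = NL. Properties 1 and 2 give E Σ_θ |Z_θ| ≤ KtL. So the terms 5L contribute at most

5KtL² ≤ 400(t+m)²L³ ≤ 0.04N/L.

Let M_I be the largest multiplicity of an address among X_{I,1}, …, X_{I,K}. It is at most one plus the number of equal pairs, so EM_I ≤ 1 + K²/(2N) ≤ 2.

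A cell belongs to at most M_I of the sets Z_{(I,i)}, and at most t|I| cell reads occur during I. So the remaining terms contribute at most

2ρ Σ_I 2t|I| = 4tN/K ≤ 0.05N/L.

By (2), the advantage is at least 0.2/L − 2/N > 1/(10L), a contradiction. ∎

### 4.3 Part (b): no duplication

Suppose t < N/80. Set T = ⌊N/(20m)⌋ and K = 40(m+L). Use K labels, each with the whole read phase as its interval, so ρ = 1/K.

Let C(x) be the set of cells holding ball x after the N writes. These sets are disjoint, have size at most one, and are independent of X₁, …, X_K. Choose Z_i = C(X_i).

At most Tm ≤ N/20 distinct balls are in a register at the start of some read. No other ball is written during the read phase. So at any read time, a read of a fresh uniform x would meet C(x) with probability at least 0.8. As before, Lemma 7 gives

EA ≥ T(0.4K − m)/K ≥ 0.3T.

For fixed τ and a fixed pair (σ,y), at most t addresses x have C(x) meeting P_τ(σ,y). There are at most 2^{m+L} pairs (σ,y). By the upper bound of Lemma 7, the actual read τ meets an expected number of at most 2Kt/N + m + L of the sets Z_i. Therefore

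EΠ ≤ T(4t/N + 2(m+L)/K) + 5LK ≤ 0.1T + 200L(m+L).

If m ≤ c₀√(N/L) with c₀ small enough, the last term is at most 0.05T. By (2), the advantage is at least 0.15 − 2/N, a contradiction. ∎

## 5. Proof of Theorem 4

Write a uniform string z ∈ {0,1}^N, one bit per address. Let M(z) be the resulting server memory, which also depends on ω. Then read independent uniform addresses x₁, …, x_T, where T = ⌊N/(20tw)⌋. In this section, times 1, …, T refer to these reads.

Let U_τ be the set of cells read at times 1, …, τ−1, and define

R_τ(x) = P_τ(σ_τ, x) ∖ U_τ.

These are the new cells that a read of x at time τ would see. Call (x, τ′, τ), with τ′ < τ, a *conflict* if R_{τ′}(x) meets R_τ(x).

**Step 1: conflicts are rare.** Fix τ. For i < τ, let ξ_i^σ indicate that R_i(x_i) meets P_τ(σ, x_i). Let 𝓕_i be generated by ω, z and x₁, …, x_i.

The conditional mean of ξ_i^σ is the fraction of addresses x for which R_i(x) meets P_τ(σ,x). In the notation of Lemma 7, there are therefore at most Nμ(σ_τ) conflicts with last time τ.

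Let E_i be the event that read τ reads a cell that was first read, within the read phase, at time i. This event can be tested efficiently from the addresses. At most t of the events E_i occur, so Σ_i Pr[E_i] ≤ t.

Now change the experiment by making request τ a read of x_i. The probability of E_i becomes exactly Eξ_i^{σ_τ}. By obliviousness, this is at most Pr[E_i] + 1/N. Summing over i gives Eν(σ_τ) ≤ t + 1.

Put D = t + m + 1. Lemma 7 gives Eμ(σ_τ) ≤ 2D. So the expected total number of conflicts is at most 2NTD.

**Step 2: fix the transcript.** By Markov's inequality, with probability at least 3/4 there are at most 8NTD conflicts.

With probability at least 1 − NT/N³ ≥ 3/4, the following also holds for every pair (τ,x): a read of x in place of request τ would return z_x.

Hence we can fix ω and x₁, …, x_T so that both properties hold for at least half of all strings z.

Group these strings by σ₁ and the server's replies to the T reads. There are at most 2^{m+Ttw} ≤ 2^{N/10} groups, so some group Z has size at least 2^{0.9N−1}. All states σ_τ, all client messages in the read phase, and all sets R_τ(x) are the same for every z ∈ Z.

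**Step 3: each R_τ(x) is a recovery set.** Consider a read of x in place of request τ. Its message is the same throughout Z. Each cell it reads falls into one of three cases.

- The cell was written in the read phase, possibly by this message. Its content is then fixed throughout Z.
- It was not written in that phase, but lies in U_τ. Its content appears in an earlier reply, so it is again fixed.
- Otherwise it lies in R_τ(x) and still has its content from M(z).

So on Z, the answer z_x is a function of M(z) restricted to R_τ(x).

**Step 4: extract the code.** All but at most N/10 addresses have at most 80TD conflicts. For each such address x, the conflicts form a graph on the T times with average degree at most 160D. By Turán's theorem, it has an independent set of size at least T/(160D+1). This gives that many pairwise disjoint recovery sets for x.

Delete the coordinates of the other addresses. The projection of Z still has at least 2^{0.8N−1} elements, whereas

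Σ_{i≤N/5} binom(N, i) ≤ 2^{0.73N}.

By the Sauer–Shelah lemma [13], Z shatters a set W of at least N/5 of the remaining coordinates.

For each y ∈ {0,1}^W, choose z ∈ Z extending y, and encode y as M(z). Every bit of y has at least

T/(160D+1) = Ω( N/(tw(t+m)) )

pairwise disjoint recovery sets, each of size at most t. ∎

## 6. What remains open

The optimal exponent of N for one-round ORAM, measuring bandwidth plus client memory, is 1/2 for balls-in-bins schemes and 0 in general. I do not prove that the subpolynomial factor in Theorem 1 is optimal. By Theorem 4, making it polylogarithmic with near-linear space would also produce locally decodable codes of near-linear length with polylogarithmically many queries.
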